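\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}

\title{Tracking the Minimum Spanning Tree Cost\\ within a Constant Factor in Polylogarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

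\begin{document}
\maketitle

\begin{abstract}
In the \emph{streaming MST problem}, $n$ points of $[\Delta]^d$ arrive one at a time, and an algorithm with small memory has to estimate the cost of their minimum spanning tree. In high dimension, earlier one-pass algorithms either lose a factor $\tilde O(\log n)$ [Chen-Jayaram-Levi-Waingarten, STOC 2022] or use $n^{\Omega(1)}$ space to reach a constant factor [Chen-Cohen-Addad-Jayaram-Levi-Waingarten, STOC 2023].
We show that on insertion-only streams, in any order, a constant factor is achievable with $d\cdot\polylog(nd\Delta)$ bits. The algorithm stores polylogarithmically many points and only evaluates distances between them, so it works in every metric space. Its estimate is correct at all times. The same method gives a one-pass constant-factor approximation to the cost of uniform facility location.
\end{abstract}

\section{Introduction}
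In the \textit{geometric streaming model}, the input is a sequence of points $p_1,\dots,p_n$ from a metric space, typically $[\Delta]^d$ with the $\ell_1$ or $\ell_2$ distance. An algorithm reads the sequence once and reports the approximate optimum of a problem on these points. Two of the basic problems in this model, both studied by Indyk~\cite{Ind04}, are the cost of the minimum spanning tree (MST) and the cost of uniform facility location. When the dimension is high, the aim is to use space polynomial in $d$, $\log n$ and $\log\Delta$.

Let $\mathrm{cost}_t$ be the optimum for $p_1,\dots,p_t$. We say that an algorithm with outputs $z_1,\dots,z_n$ provides \textit{$\alpha$-tracking} if, for every stream fixed in advance,
\[
\Pr\bigl[\,\forall t\in[n]:\ \mathrm{cost}_t\le z_t\le\alpha\cdot\mathrm{cost}_t\,\bigr]\ge 1-1/n .
\]
This paper asks whether $\alpha$ can be a constant in such small space. To our knowledge, this was open for both problems even when points are never deleted and only the final output has to be correct.

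\paragraph{Approximation factor}
Frahling, Indyk and Sohler~\cite{FIS05} gave a $(1+\epsilon)$-approximation for MST in space exponential in $d$. In high dimension, tree embeddings give a factor $O(\log^2 n)$ in small space~\cite{Ind04,AIK08}, which Chen, Jayaram, Levi and Waingarten~\cite{CJLW22} improved to $\tilde O(\log n)$. The work closest to ours is by Chen, Cohen-Addad, Jayaram, Levi and Waingarten~\cite{CCJLW23}, who obtained a factor $\tilde O(\epsilon^{-2})$ in $n^{O(\epsilon)}$ space.

For facility location, Czumaj et al.~\cite{CFJKVY22} obtained a constant factor in $\mathrm{poly}(d\log\Delta)$ space with two passes, or with one pass over a randomly ordered stream. With one pass in arbitrary order, their factor is $O(d/\log d)$ in that space and $O(1/\epsilon)$ in $n^{O(\epsilon)}$ space. The arbitrary-order algorithms above also allow deletions, but we know of no constant-factor algorithm in small space that takes advantage of their absence.

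\paragraph{Space lower bounds}
A factor close to $1$ is out of reach. In one pass, approximating Euclidean MST within a factor better than $1.10$ takes $\Omega(\sqrt n)$ bits~\cite{CCJLW23}, and a $1.085$-approximation for facility location is also impossible in small space~\cite{CFJKVY22}. These bounds say nothing about larger constants.

\paragraph{Our contributions}
We settle the question for insertion-only streams. Our algorithms access the metric only by storing points and evaluating distances between them.

\begin{theorem}[informal]\label{thm:informal}
In every metric space with aspect ratio $\Delta$, there are one-pass algorithms that provide $O(1)$-tracking of the MST cost and of the uniform facility location cost on insertion-only streams. They store $\polylog(n\Delta)$ points and evaluate $\polylog(n\Delta)$ distances per update.
\end{theorem}

The shortest traveling salesman tour and the minimum Steiner tree are within a factor $2$ of the MST, so we get the following.

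\begin{corollary}
For insertion-only streams in $[\Delta]^d$ under $\ell_1$, $\ell_2$ or $\ell_\infty$, the costs of MST, traveling salesman, Steiner tree and uniform facility location admit $O(1)$-tracking with $d\cdot\polylog(nd\Delta)$ bits.
\end{corollary}

We also observe that any fixed factor below $\sqrt2$ for Euclidean MST, or below $2$ for MST in $\ell_\infty$, takes $\Omega(n)$ bits (Theorem~\ref{thm:lower}).

The difficulty in one pass is that a sampled point sees only the points after it. Connecting each point to its nearest later point is the greedy online Steiner tree algorithm run backwards, which loses a factor $\Theta(\log n)$~\cite{IW91}. The loss occurs already on a line, where a net at each of $\log n$ resolutions costs as much as the whole tree.

Our way of removing it resembles the strategy by which Chou, Lei and Nakkiran~\cite{CLN19}, building on~\cite{BCIW16,BCINWW17}, showed that \textsf{CountSketch} tracks the $\ell_2$ norm. They fix part of the randomness, remove the part of the quantity that the sketch gets exactly right, and bound the remainder by chaining over nets of the insertion-only stream. For us, the exact part consists of the connected components that a sampled point can see in full. We show that the remainder is a geometric series across resolutions. Remark~\ref{rmk:compare} compares the two arguments.

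Section~\ref{sec:prelim} sets up the nets and the sampling procedure, and Section~\ref{sec:mst} proves the result for MST. Section~\ref{sec:more} treats facility location and the lower bound. Section~\ref{sec:conclusion} lists what remains open.

\section{Preliminaries}\label{sec:prelim}
Let $n\ge2$ be a known upper bound on the length of the stream. We write $P$ for the multiset of its points, and treat points at different stream positions as different elements. For MST, all nonzero distances lie in $[1,\Delta]$. Balls $B(x,\rho)$ are closed, logarithms are to base $2$, and $L=\lceil\log(n\Delta)\rceil+10$. A \textit{scale} is a number $r=2^i$ with $-1\le i\le\lceil\log\Delta\rceil$. There are at most $L$ scales.

\subsection{MST, components and length}
Let $W$ be the MST cost of $P$. For $A\subseteq P$, let $G_r[A]$ be the graph on $A$ that joins points at distance at most $r$, and let $c_r(A)$ be its number of components. Kruskal's algorithm shows that $W=\int_0^\infty(c_t(P)-1)\,dt$. This identity underlies the sublinear algorithms of~\cite{CRT05,CS09}. Since $c_t(P)$ is nonincreasing in $t$ and constant on $[0,1)$, summing over scales gives
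\begin{equation}\label{eq:kruskal}
\sum_r r\,(c_r(P)-1)\ge W/2
\qquad\text{and}\qquad
\sum_r r\,(c_{r/2}(P)-1)\le 4W .
\end{equation}

For the analysis of MST only, embed $P$ isometrically in $\ell_\infty^n$ and draw the edges of a minimum spanning tree as segments. Let $T$ be the resulting connected set. Let $\mu$ be the sum of the length measures of the segments, so that $\mu(T)=W$. We use two facts.
\begin{itemize}
\item[(F1)] For every point $x$ and Borel set $U\subseteq T$, the set $\{\dist(x,y):y\in U\}$ has Lebesgue measure at most $\mu(U)$. This holds because $\dist(x,\cdot)$ is $1$-Lipschitz.
\item[(F2)] If $x\in T$ and $T\not\subseteq B(x,\rho)$, then $\dist(x,\cdot)$ maps $T\cap B(x,\rho)$ onto $[0,\rho]$, because $T$ is connected. In particular, $\mu(B(x,\rho))\ge\rho$.
\end{itemize}

\subsection{Nets for insertion-only streams}\label{sec:nets}
We need a net for which membership of a point depends only on that point and the later ones. We use random priorities, as in least-element lists~\cite{Coh97} and sliding-window sampling~\cite{BDM02}.

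Let $h^*=\lceil\log n\rceil$. Each arriving point $p$ receives an independent \textit{level} $h(p)\in\{0,\dots,h^*\}$, where $\Pr[h(p)\ge i]=2^{-i}$ for $0\le i\le h^*$.

\begin{definition}[survivors]
At scale $r$, a point $p$ is \emph{alive} from its arrival until it is \emph{killed} by the arrival of a point $q$ with $h(q)>h(p)$ and $\dist(p,q)\le r/(4L)$. The points alive at the end are the \emph{survivors}, and $N_r$ denotes their set.
\end{definition}

\begin{lemma}\label{lem:net}
Let $\kappa=128L^3$.
\begin{enumerate}
\item[(a)] Every point $p$ is within distance $r/4$ of a point of $N_r$ that arrives no earlier than $p$.
\item[(b)] With probability at least $1-1/(2n^2)$, the following holds at all scales $r$. Every set $A$ of more than $8L^2$ simultaneously alive points satisfies
\[
\mu\Bigl(\bigcup_{x\in A}B(x,r/2)\Bigr)\ge |A|\,r/\kappa .
\]
In particular, at most $\kappa\max\{1,W/r\}$ points are alive at any time.
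\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta=r/(4L)$. For (a), move from $p$ to its killer, then to the killer of that point, and so on. The level increases at every step, so we reach a survivor after at most $L$ steps, each of length at most $\eta$.

For (b), fix a scale, a time, and a ball of radius $\eta/2$ centered at a point of $P$. Fix also a level $i<h^*$. Scan the points that have arrived in the ball and have level at least $i$, starting from the latest. Each has level above $i$ independently with probability $1/2$. Once we meet such a point, all further points of level $i$ in the scan are dead. Hence the ball has $8L$ or more alive points of level $i$ with probability at most $2^{-8L}$. For level $h^*$, this probability is at most $\binom{n}{8L}n^{-8L}\le2^{-8L}$. There are at most $n^2L^2$ choices in total. So, except with probability $1/(2n^2)$, every such ball has at most $8L^2$ alive points at every time.

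In that case, a maximal subset of $A$ with pairwise distances above $\eta/2$ has at least $|A|/(8L^2)>1$ points. The balls of radius $\eta/4$ around them are disjoint, and each has measure at least $\eta/4$ by (F2). Their total measure is at least $|A|r/\kappa$.
\end{proof}

By (a), the single set $N_r$ restricts to a net of every suffix of the stream. We call the levels \textit{good} if the event in (b) holds.

\subsection{Sampling monitors}
A \textit{monitor} for $p$ is a deterministic procedure that starts when $p$ arrives and reads the later points together with their levels. It may declare $p$ dead and stop. While $p$ is alive, the monitor can report a value $v_p$. We estimate sums of such values by sampling points and dropping them when they die, as in the distinct elements algorithm of~\cite{CVM22}.

\begin{lemma}\label{lem:sample}
Let $b\ge1$ and $\gamma,\beta\in(0,1)$, and let $\sigma=Cb^2\gamma^{-2}\log(n/\beta)$ for a large constant $C$. Fix the stream and the levels. Suppose that $|v_p|\le b$ for all $p$, and let $Q$ be the largest number of simultaneously alive points. There is an algorithm that does not know $Q$, runs $O(\sigma\log n)$ monitors at a time, and with probability at least $1-\beta$ returns $\sum_{p\text{ alive at the end}}v_p$ up to additive error $\gamma Q$. If $Q\le\sigma$, its answer is exact.
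\end{lemma}
The proof is standard and appears in Appendix~\ref{app:impl}.

\section{Polylogarithmically many points provide $O(1)$-tracking of MST}\label{sec:mst}
We now state and prove the main result.

\begin{theorem}\label{thm:mst}
In every metric space with nonzero distances in $[1,\Delta]$, there is a one-pass algorithm that provides $500$-tracking of the MST cost on insertion-only streams. It stores $L^{O(1)}$ points and $L^{O(1)}$ further bits, and evaluates $L^{O(1)}$ distances per update.
\end{theorem}

\begin{remark*}
We have not optimized the factor or the exponent. Both are absolute constants that do not depend on the metric.
\end{remark*}

\subsection{Proof of Theorem~\ref{thm:mst}}
Fix a scale $r$. Map each point of $P$ to a survivor within distance $r/4$, with survivors mapped to themselves. Points at distance at most $r/2$ have images at distance at most $r$. Also, every component of $G_r[P]$ contains a survivor. Therefore
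\begin{equation}\label{eq:sandwich}
c_r(P)\le c_r(N_r)\le c_{r/2}(P).
\end{equation}

For $p\in N_r$, let $F_p$ be the set of survivors that arrive after $p$. A component of $G_r[F_p]$ is \textit{adjacent} to $p$ if it meets $B(p,r)$. Let $k_p$ be the number of adjacent components. If the survivors are inserted in reverse order of arrival, then inserting $p$ changes the number of components by $1-k_p$. Telescoping along this increasing sequence of sets gives
\begin{equation}\label{eq:telescope}
c_r(N_r)=\sum_{p\in N_r}(1-k_p).
\end{equation}
Each term depends only on $p$ and the points after it. A small monitor cannot compute $k_p$, so we compute a lower bound on it.

\paragraph{The monitor}
Let $H=32L$, let $K$ be the power of two in $[16L,32L)$, and let $M=2HK\kappa$. The monitor for $p$ keeps a radius $R$, initially $Kr$, and a list of all later points in $B(p,R)$ that are currently alive. Whenever the list has more than $M$ points, it halves $R$ and trims the list. If $R$ reaches $r$, it discards the list permanently, and we call $p$ \textit{blind}. It also records whether any later point, alive or not, has landed in $B(p,r/2)$. Pseudocode is in Appendix~\ref{app:impl}.

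Let $R_p\in\{r,2r,4r,\dots,Kr\}$ be the final radius. The monitor reports $v_p=1-\hat k_p$, where $\hat k_p$ is defined as follows.
\begin{itemize}
\item Suppose that $p$ is not blind. Call an adjacent component \textit{closed} if it lies inside $B(p,R_p-r)$, and \textit{open} otherwise. Let $\hat k_p$ be the number of closed components, plus $1$ if there is an open one.
\item Suppose that $p$ is blind. Call all adjacent components open. Let $\hat k_p=1$ if some later point lies in $B(p,r/2)$, and $\hat k_p=0$ otherwise.
\end{itemize}
In the first case the final list is $F_p\cap B(p,R_p)$. It contains all neighbors in $F_p$ of every point in $B(p,R_p-r)$, so the monitor can identify the closed components. An open component exists exactly when some listed point in $B(p,r)$ lies in no closed component. Thus the monitor can compute $v_p$, and $|v_p|\le M$.

Our estimator before sampling, and its error at scale $r$, are
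\[
\Phi=\sum_r r\Bigl(\sum_{p\in N_r}v_p-1\Bigr)
\qquad\text{and}\qquad
E_r=\sum_{p\in N_r}(k_p-\hat k_p).
\]
By \eqref{eq:telescope},
\begin{equation}\label{eq:decompose}
\Phi=\sum_r r\,(c_r(N_r)-1)+\sum_r rE_r .
\end{equation}

Closed components contribute nothing to $E_r$. An open component is either very long or lies near a ball that contains a lot of the tree. The next definition records this.

\begin{definition}[witness set]\label{def:witness}
A \emph{witness set at scale $r$} is a set $S\subseteq P$ with pairwise distances above $r/2$, together with a radius $R(x)\in\{r,2r,4r,\dots,Kr\}$ for each $x\in S$, such that
\[
R(x)=Kr\qquad\text{or}\qquad\mu\bigl(B(x,3R(x)+r/2)\bigr)\ge4H\,R(x).
\]
The weight of $x$ is $w(x)=\min\{1,2r/R(x)\}$, and $w(S)=\sum_{x\in S}w(x)$.
\end{definition}

The first key lemma bounds the error at one scale by the weight of witnesses.

\begin{lemma}\label{lem:witness}
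Suppose that the levels are good. At every scale $r$ there are witness sets $S_r$ and $S_r'$ with $0\le E_r\le w(S_r)+w(S_r')$. If $r\ge2\diam(P)$, then $E_r=0$.
\end{lemma}

A witness set at a single scale can have $r\cdot w(S_r)=\Omega(W)$, so bounding the scales separately would lose a factor $L$. The second key lemma chains them together.

\begin{lemma}\label{lem:chain}
For any choice of a witness set $S_r$ at each scale $r<2\diam(P)$,
\[
\sum_r r\cdot w(S_r)\le58\,W .
\]
\end{lemma}

We prove both lemmas in Section~\ref{sec:keylemmas}. The theorem follows from them.

\begin{proof}[Proof of Theorem~\ref{thm:mst}]
Every prefix is itself a stream of length at most $n$. It therefore suffices to show that the final output is correct with probability at least $1-1/n^2$.

Condition on good levels. By \eqref{eq:kruskal} and \eqref{eq:sandwich}, the first sum in \eqref{eq:decompose} lies in $[W/2,4W]$. By Lemmas~\ref{lem:witness} and~\ref{lem:chain}, the second lies in $[0,116W]$. Hence $W/2\le\Phi\le120W$.

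At each scale, estimate $\sum_{p\in N_r}v_p$ by Lemma~\ref{lem:sample} with $b=M$, $\gamma=1/(4L\kappa)$ and $\beta=1/(2Ln^2)$. If $r>W$, then Lemma~\ref{lem:net} gives $Q\le\kappa\le\sigma$, and the estimate is exact. If $r\le W$, then $Q\le\kappa W/r$, so this scale contributes an error of at most $r\gamma Q\le W/(4L)$.

Accounting for the levels and all the scales, the resulting estimate $\hat\Phi$ satisfies $|\hat\Phi-\Phi|\le W/4$ with probability at least $1-1/n^2$. We output $4\hat\Phi$, which then lies in $[W,481W]$.

There are $O(\sigma L^2)$ monitors, each storing $O(M)$ points, and both $\sigma$ and $M$ are $L^{O(1)}$. An update or a query takes time polynomial in the number of stored points.
\end{proof}

\subsection{Proofs of the witness and chaining lemmas}\label{sec:keylemmas}

\begin{proof}[Proof of Lemma~\ref{lem:witness}]
Let $u_p$ be the number of open components of $p$. Let $S_r'$ be the set of blind survivors with $\hat k_p=0$.

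If $p$ is not blind, then $k_p-\hat k_p=(u_p-1)^+$. If $p$ is blind and $\hat k_p=1$, then Lemma~\ref{lem:net}(a) gives a point of $F_p$ within distance $r/2+r/4$ of $p$. So $k_p\ge1$, and again $k_p-\hat k_p=(u_p-1)^+$. If $p\in S_r'$, then $k_p-\hat k_p=u_p$. Altogether,
\begin{equation}\label{eq:error}
0\le E_r\le\sum_{p\in N_r}(u_p-1)^++|S_r'| .
\end{equation}
If $r\ge2\diam(P)$, then $u_p\le1$ for all $p$. Moreover $S_r'$ is empty, because a blind point has later points and they are all within distance $r/2$. So $E_r=0$ in this case.

Next, suppose that $R_p<Kr$. At some time, more than $M$ points were alive in $B(p,2R_p)$. By Lemma~\ref{lem:net}(b),
\[
\mu\bigl(B(p,2R_p+r/2)\bigr)\ge Mr/\kappa=2HKr\ge4HR_p .
\]
Consequently, whatever the value of $R_p$,
\begin{equation}\label{eq:valid}
\text{every $x\in B(p,R_p)$ satisfies the displayed condition of Definition~\ref{def:witness} with $R(x)=R_p$.}
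\end{equation}
A point of $S_r'$ has no later point within distance $r/2$, so the points of $S_r'$ are more than $r/2$ apart. By \eqref{eq:valid}, $S_r'$ with $R(x)=r$ is a witness set, and its weight is $|S_r'|$.

It remains to bound the sum in \eqref{eq:error}. Insert the survivors in reverse order, and mark components as follows. Just before inserting $p$, give a \textit{fresh mark} to each open component of $p$ that is unmarked. Then insert $p$, and let the merged component be marked if one of its parts was. The merge reduces the number of marked components by at least $(u_p-1)^+$. Hence $\sum_p(u_p-1)^+$ is at most the number of fresh marks.

Any two sets that receive fresh marks are more than $r$ apart. Indeed, when the second one is marked, it is a component of the current graph, and the first lies in a different component.

Let $A$ be a set that receives a fresh mark just before $p$ is inserted. We choose $\max\{1,R_p/(2r)\}$ points of $A\cap B(p,R_p)$ with pairwise distances above $r$. First choose $x_0\in A\cap B(p,r)$. If $R_p\ge4r$, then since $A$ is open, it contains a path with steps of length at most $r$ from $x_0$ to a point outside $B(p,R_p-r)$. For $1\le i<R_p/(2r)$, let $x_i$ be the first point of this path outside $B(p,2ir)$. Then
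\[
2ir<\dist(p,x_i)\le(2i+1)r,
\]
so these points are as required. Give each of them the radius $R_p$. Their weights sum to $1$.

Let $S_r$ consist of the points chosen for all fresh marks. They are pairwise more than $r$ apart, so $S_r$ is a witness set by \eqref{eq:valid}. Its weight is the number of fresh marks.
\end{proof}

For the chaining lemma, we charge each witness to the part of $T$ around it. A point of $T$ will pay mostly near one scale, namely the first at which the tree around it becomes dense.

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
For $y\in T$, define
\[
s(y)=\min\bigl\{s\in\{\tfrac12,1,2,4,\dots\}:\ \mu(B(y,s))\ge Hs\bigr\},
\]
with $s(y)=\infty$ if there is no such $s$. For $x\in S_r$, let
\[
U_{r,x}=\{y\in T\cap B(x,r/8):\ s(y)>r/8\}.
\]
We first show that
\begin{equation}\label{eq:vitali}
\frac r8\le\mu(U_{r,x})+\frac4H\,\mu(B(x,r/4)).
\end{equation}

Let $Y=(T\cap B(x,r/8))\setminus U_{r,x}$. For $y\in Y$, the ball $B(y,s(y))$ lies inside $B(x,r/4)$. Select disjoint balls $B(y_i,s_i)$ from this family greedily, in order of nonincreasing radius, until no more can be added. The process ends because each ball has measure at least $H/2$. By disjointness,
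\[
\sum_is_i\le\mu(B(x,r/4))/H .
\]
The ball of any $y\in Y$ meets a selected ball of at least the same radius. Hence the balls $B(y_i,2s_i)$ cover $Y$, and the image of $Y$ under $\dist(x,\cdot)$ has measure at most $\sum_i4s_i$. By (F1), the image of $U_{r,x}$ has measure at most $\mu(U_{r,x})$. Some point of $P$ is at distance at least $\diam(P)/2>r/4$ from $x$, so by (F2) the two images cover $[0,r/8]$. This proves \eqref{eq:vitali}.

Multiply \eqref{eq:vitali} by $8w(x)$ and sum over all witnesses. At each scale the balls $B(x,r/4)$ are disjoint, and $w(x)\le1$. Therefore
\begin{equation}\label{eq:chain}
\sum_r r\cdot w(S_r)\le8\int_T\ \sum_r\ \sum_{x\in S_r:\ y\in U_{r,x}}w(x)\ d\mu(y)+\frac{32L}{H}\,W .
\end{equation}

Fix $y\in T$. At each scale, at most one $x\in S_r$ has $y\in U_{r,x}$. For such an $x$ we have $s(y)>r/8$, and so $r\le4s(y)$, since $r$ and any finite $s(y)$ are powers of two. There are two cases.
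\begin{itemize}
\item If $R(x)=Kr$, then $w(x)=2/K$. Over all scales, these terms contribute at most $2L/K\le1/8$.
\item Otherwise, $B(y,4R(x))$ contains $B(x,3R(x)+r/2)$ and so has measure at least $4HR(x)$. Thus $s(y)\le4R(x)$. In particular $s(y)$ is finite, and $w(x)\le\min\{1,8r/s(y)\}$. Writing $r=2^js(y)$, these terms contribute at most
\[
\sum_{j\le2}\min\{1,2^{j+3}\}=7 .
\]
\end{itemize}
The integrand in \eqref{eq:chain} is therefore at most $7+1/8$. Since $H=32L$, the right-hand side is at most $57W+W$.
\end{proof}

\begin{remark}\label{rmk:compare}
In~\cite{CLN19}, direct chaining fails because it is dominated by the diagonal of a quadratic form, which the sketch reproduces exactly. The authors condition on the hash function, remove the diagonal, and build nets for the monotone path that remains. Here we condition on the levels, and the closed components play the role of the diagonal. The individual steps differ. Our nets live in the metric space, and we bound the links of the chain by length rather than by the Hanson--Wright inequality.

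Exploring small neighborhoods and charging large ones also appears in~\cite{CS09,CCJLW23}. The streaming algorithm of~\cite{CCJLW23} recovers neighborhoods by locality-sensitive hashing, at a cost of $n^{O(\epsilon)}$ space. Because of \eqref{eq:telescope}, we never need the part of a neighborhood that arrived before its center.
\end{remark}

\section{Facility location and a lower bound}\label{sec:more}
In uniform facility location we are given an opening cost $f>0$, and the optimum is
\[
\OPT=\min_F\Bigl(f|F|+\sum_{p\in P}\dist(p,F)\Bigr),
\]
where $F$ ranges over finite nonempty subsets of the metric space. A sample that only looks forward may count one facility once at each of $\log n$ scales. As before, we cancel the repetitions that a monitor can see, and bound the rest along a chain of nets.

\begin{theorem}\label{thm:fl}
In every metric space, there is a one-pass algorithm that provides $O(1)$-tracking of the uniform facility location cost on insertion-only streams. It stores $O(\log^5n)$ points, with $O(\log n)$ further bits for each.
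\end{theorem}
The bound does not depend on the aspect ratio. The proof is in Appendix~\ref{app:fl}.

The factor in Theorem~\ref{thm:mst} cannot be brought close to $1$.

\begin{theorem}\label{thm:lower}
Let $\epsilon\in(0,1/4)$ and $n\ge20/\epsilon$. There is $d=O(\epsilon^{-2}\log n)$ for which the following holds. Suppose that a one-pass algorithm, given at most $n$ insertions from $\{-1,0,1\}^d$, returns a value in $[W,\alpha W]$ with probability at least $2/3$. If $\alpha\le(1-\epsilon)\sqrt2$ under $\ell_2$, or $\alpha\le(1-\epsilon)2$ under $\ell_\infty$, then it uses $\Omega(\epsilon n)$ bits.
\end{theorem}
The hard instance is a star whose center may or may not have arrived earlier. It is modeled on the lower bounds of Agarwal and Sharathkumar~\cite{AS10} for extent problems. The proof is in Appendix~\ref{app:lower}.

\section{Conclusion}\label{sec:conclusion}
On insertion-only streams, polylogarithmically many stored points suffice to track the costs of MST and uniform facility location within a constant factor, in any metric.

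Our algorithms do not handle deletions, since deleting a killer could revive points that were discarded. Whether a constant factor is possible in small space for dynamic Euclidean streams is not resolved here. Our constants are also far from the lower bounds. In particular, we do not know whether a factor $2+\epsilon$ is achievable for MST in every metric.

\appendix

\section{Implementation of the monitors}\label{app:impl}
The level of a point is drawn once, when it arrives, and is shown to all running monitors. It is stored with every copy of the point.

\begin{algorithm}[H]
\caption{The MST monitor for a point $p$ at scale $r$}
\begin{algorithmic}[1]
\State $R\gets Kr$, $\ \mathit{list}\gets\emptyset$, $\ \mathit{near}\gets0$.
\For{each later point $q$}
  \If{$q$ kills $p$} declare $p$ dead and stop. \EndIf
  \If{$\dist(p,q)\le r/2$} $\mathit{near}\gets1$. \EndIf
  \State Remove from $\mathit{list}$ the points that $q$ kills.
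  \If{$R>r$ and $\dist(p,q)\le R$} add $q$ to $\mathit{list}$. \EndIf
  \While{$|\mathit{list}|>M$}
    \State $R\gets R/2$, $\ \mathit{list}\gets\mathit{list}\cap B(p,R)$.
    \If{$R=r$} $\mathit{list}\gets\emptyset$. \EndIf
  \EndWhile
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
For each rate $\pi\in\{1,1/2,\dots,2^{-h^*}\}$, select each arriving point independently with probability $\pi$, and run monitors for the selected points that are alive. Abandon the rate once there are more than $\sigma$ of them. At the end, take the largest remaining rate $\pi$ and return $1/\pi$ times the sum of its values. (Return $0$ if no rate remains.) If $Q\le\sigma$, then rate $1$ remains and the answer is exact.

Otherwise, since $Q\le n$, some rate $\pi^*$ has $\sigma/4<\pi^*Q\le\sigma/2$. By a Chernoff bound and a union bound over time, it is abandoned with probability at most $ne^{-\sigma/6}$.

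For each $\pi\ge\pi^*$, consider the sum of $v_p$ over the selected points that are alive at the end, whether or not the rate was abandoned. Its terms are independent and bounded by $b$, and its variance is at most $\pi Qb^2$. By Bernstein's inequality, it deviates from its mean by more than $\gamma\pi Q$ with probability at most $2\exp(-\gamma^2\sigma/(12b^2))$. A union bound over the rates completes the proof.
\end{proof}

\section{Proofs for facility location and the lower bound}

\subsection{Facility location}\label{app:fl}
Let $P$ be nonempty and let $k=\OPT/f\ge1$. Let $\cD=\{2^{-i}f:0\le i\le h^*\}$. Using the levels of Section~\ref{sec:nets}, give each point the radius $\rho(p)=2^{-h(p)}f$. Then $\Pr[\rho(p)\le r]=r/f$ for $r\in\cD$, which is the opening probability in Meyerson's online algorithm~\cite{Mey01}.

Say that $q$ is \textit{$r$-close} to $p$ if $\rho(q)\le r$ and $\dist(p,q)\le r$. Let $D(p)$ be the least $r\in\cD$ with $r\ge\rho(p)$ such that some later point seen so far is $r$-close to $p$. Set $D(p)=\infty$ if there is none. In this subsection, $p$ is \textit{alive} while $D(p)>\rho(p)$. Its value is $v_p=1$ if $D(p)=\infty$, or if some later point $q$ satisfies
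\begin{equation}\label{eq:partner}
\rho(q)\le D(p)\qquad\text{and}\qquad D(p)/4<\dist(p,q)\le2D(p).
\end{equation}
Otherwise $v_p=0$. A monitor stores only $p$, its level, and two bits for each $r\in\cD$. Let $V$ be the sum of $v_p$ over the points alive at the end.

We will use the following observation.
\begin{equation}\label{eq:separated}
\text{Two alive points with the same finite value $D$ of $D(\cdot)$ are more than $D/2$ apart.}
\end{equation}
Indeed, both have radius at most $D/2$, so otherwise the later one would be $(D/2)$-close to the earlier one.

\begin{lemma}\label{lem:fl-lower}
$\E V\ge k/80$.
\end{lemma}
\begin{proof}
Call $p$ \textit{lonely} if no other point, earlier or later, is $\rho(p)$-close to $p$. Lonely points are alive. We first show that $V$ is at least their number.

Let $p$ be alive with $v_p=0$, and put $D=D(p)$. Let $Y$ be the set of later points in $B(p,2D)$ with radius at most $D$. This set is nonempty, and it lies in $B(p,D/4)$ because \eqref{eq:partner} fails. By the minimality of $D$, all its points have radius exactly $D$. Let $g(p)$ be the last point of $Y$. It is alive, since a later point that is $D$-close to it would belong to $Y$. It is not lonely, since $p$ is $D$-close to it.

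If $g(p)=g(p')$, then $D(p)=D(p')$ and $\dist(p,p')\le D/2$, so $p=p'$ by \eqref{eq:separated}. Thus there are at most as many alive points of value $0$ as alive points that are not lonely. It follows that $V$ is at least the number of lonely points.

Let $r_p$ be the largest $r\in\cD$ with $r\,|P\cap B(p,r)|\le f$. It exists because $2^{h^*}\ge n$. Considering only the event $\rho(p)=r_p$, we get
\[
\Pr[p\text{ is lonely}]\ge\frac{r_p}{2f}\Bigl(1-\frac{r_p}f\Bigr)^{|P\cap B(p,r_p)|-1}\ge\frac{r_p}{8f}.
\]
Here the power equals $1$ if $r_p=f$. Otherwise we used $(1-x)^{1/x}\ge1/4$ for $x\le1/2$.

It remains to show that $\OPT\le10\sum_pr_p$, which we do by the argument of~\cite{MP03,BCIS05}. Process the points in nondecreasing order of $r_p$, and open a facility at $p$ unless one is already open within distance $8r_p$. The connection cost is at most $8\sum_pr_p$.

The balls $B(o,2r_o)$ around the open facilities $o$ are disjoint. Every $q\in P\cap B(o,2r_o)$ has $r_q\ge r_o$. Otherwise $r_q\le r_o/2$, and a facility within distance $8r_q+2r_o\le6r_o$ of $o$ would have been open before $o$ was processed. Hence the values $r_q$ in this ball sum to at least $r_o|P\cap B(o,2r_o)|$. This is at least $f/2$, by the maximality of $r_o$ if $r_o<f$ and trivially if $r_o=f$. So the opening cost is at most $2\sum_pr_p$.
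\end{proof}

\begin{lemma}\label{lem:fl-upper}
There is a random variable $Z$ with $\E Z\le16k$ and $\E Z^2\le272k^2$ such that $V\le17Z$, and at most $(h^*+1)Z$ points are alive at any time.
\end{lemma}
\begin{proof}
Let $F$ be an optimal solution. Form $F'$ by adding to $F$ every point $p$ with $\dist(p,F)>\rho(p)/16$. Let $Z$ be $|F|$ plus the number of added points. The points are added independently, each with probability at most $16\dist(p,F)/f$. So the mean and the variance of $Z$ are at most $16k$, which gives both moment bounds.

Every point $p$ is within distance $\rho(p)/16$ of $F'$. Simultaneously alive points of the same radius $\rho$ are more than $\rho$ apart, so there are at most $|F'|\le Z$ of them. Summing over the radii bounds the number of alive points. Similarly, the points with $D(p)=\infty$ are more than $f$ apart, so there are at most $Z$ of them.

Now build nested nets $\cN_s\subseteq F'$ for $s=2^if$, $i\in\mathbb Z$. For $s$ below the least positive distance in $F'$, let $\cN_s$ be the set of distinct locations in $F'$. Let $\cN_{2s}$ be a maximal subset of $\cN_s$ with pairwise distances above $2s$. Every point of $F'$ is within distance $s+s/2+\cdots\le2s$ of $\cN_s$.

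Fix $D\in\cD$, and let $A_D$ be the set of points alive at the end with $D(p)=D$ and $v_p=1$. Every point of radius at most $D$ has a representative in $\cN_{D/32}$ within distance $D/8$. By \eqref{eq:separated}, the points of $A_D$ have distinct representatives. By \eqref{eq:partner}, each of these representatives has a different point of $\cN_{D/32}$ within distance $3D$, which we call its partner.

Let $J=\cN_{D/32}\setminus\cN_{8D}$. At most $|J|$ of the representatives lie in $J$. The others lie in $\cN_{8D}$ and are more than $8D$ apart, so their partners are distinct and lie in $J$. Hence
\[
|A_D|\le2\bigl(|\cN_{D/32}|-|\cN_{8D}|\bigr).
\]
The two nets are eight doublings apart, so the sum over $D$ telescopes to at most $16|F'|$. Adding the points with $D(p)=\infty$ gives $V\le17Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fl}]
By the two lemmas, $k/80\le\E V\le272k$ and $\E V^2=O(k^2)$. Run $m$ copies with independent levels, where $m$ is a large constant. In each copy, estimate $V$ by Lemma~\ref{lem:sample} with $b=1$, $\beta=1/(10m)$ and $\gamma=1/(51200(h^*+1))$. Each of the following events has probability at least $0.9$.
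\begin{itemize}
\item The average of the copies of $V$ is within $k/320$ of $\E V$, by Chebyshev's inequality.
\item The average of the copies of $Z$ is at most $160k$, by Markov's inequality.
\item All $m$ applications of Lemma~\ref{lem:sample} succeed.
\end{itemize}
When all three hold, the average sampling error is at most $\gamma(h^*+1)\cdot160k=k/320$. The average estimate then lies in $[k/160,273k]$. Multiplying it by $160f$ gives a value in $[\OPT,O(\OPT)]$ with probability at least $0.7$, using $O(\log^4n)$ monitors.

The median of $O(\log n)$ independent repetitions fails on a given prefix with probability at most $1/n^2$. A union bound over the prefixes gives tracking.
\end{proof}

\subsection{Lower bound for MST}\label{app:lower}
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Hoeffding's inequality, for some $d'=O(\epsilon^{-2}\log n)$ there are vectors $a_1,\dots,a_n\in\{\pm1\}^{d'}$ with pairwise Hamming distances at least $(1-\epsilon/2)d'/2$. Let $d=2d'$, and rescale the norm so that $\|a_j\|=1$. Put $\lambda=\sqrt2$ for $\ell_2$ and $\lambda=2$ for $\ell_\infty$. For $i\ne j$ we have
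\[
(1-\epsilon/2)\lambda\le\|a_i-a_j\|\le2 .
\]

Let $N=\lfloor\epsilon n/20\rfloor$ and $m=n-N$. In the indexing problem, Alice holds $A\subseteq[N]$ and sends one message to Bob, who holds $i\in[N]$ and must decide whether $i\in A$. Success probability $2/3$ requires $\Omega(N)$ bits~\cite{KNR99}.

Alice inserts $(a_j,0)$ for each $j\in A$ and sends the memory state. Bob inserts $(a_i,a_1),\dots,(a_i,a_m)$. If $i\in A$, the star centered at $(a_i,0)$ shows that $W\le m+2N$. If $i\notin A$, each of Bob's points is at distance at least $(1-\epsilon/2)\lambda$ from every other point, so $W\ge(m-1)(1-\epsilon/2)\lambda$. Finally,
\[
\frac{m-1}{m+2N}\ge1-\frac{2N+1}{n}>1-\frac\epsilon2 .
\]
The ratio between the two cases therefore exceeds $(1-\epsilon)\lambda\ge\alpha$, and the output of the algorithm tells Bob whether $i\in A$.
\end{proof}

\end{document}
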